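\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fd}{\mathfrak{d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Perfect powers represented by binary forms]{Most totally real binary forms represent finitely many perfect powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A separable binary form of degree at least $5$ is expected to take only finitely many perfect power values at coprime integers, even when the exponent varies. This is proved for a proportion of the totally real forms of degree $n$ which tends to $1$ as $n$ grows. Frey curves are attached to all triples of roots, and a comparison of their numbers of points modulo $8$ shows that solutions with large prime exponents leave behind a $2$-descent class. Most forms have no such class. A simpler argument gives finiteness for a positive proportion of forms in every degree $n\ge4$, squares being excluded when $n=4$.
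\end{abstract}

\maketitle

\section{Introduction}

Let
\[
F(x,y)=f_0x^n+f_1x^{n-1}y+\cdots+f_ny^n
\]
be a binary form of degree $n\ge3$ with integer coefficients and discriminant $\Delta\neq0$. Given a non-zero integer $d$, the \emph{generalized superelliptic equation} is
\begin{equation}\label{main}
F(x,y)=dz^l,\qquad \gcd(x,y)=1,\quad z\ne0,\quad l\ge2.
\end{equation}
When $y$ is fixed, linear forms in logarithms bound $l$ for solutions with $|z|>1$ \cite{ST}. When $y$ is free they do not apply, and one asks:
\begin{itemize}
\item Are there finitely many solutions for each exponent?
\item Is the exponent bounded?
\item What happens for a typical form?
\end{itemize}

Put $f(x)=F(x,1)$. Call $F$ \emph{totally real} if $f$ has $n$ real roots $\theta_1<\cdots<\theta_n$. Forms are ordered by their height $\max|f_i|$. A positive proportion of the forms of degree $n$ are totally real, and all densities below are taken among these.

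\subsection{Finiteness}
Darmon and Granville \cite[Theorem 1]{DG} answered the first question: (\ref{main}) has finitely many solutions for each $l\ge\max\{2,7-n\}$. Billerey \cite{Bil} conjectured that $z=\pm1$ whenever $l$ is a large enough prime, as would follow from the $abc$ conjecture. Bennett and Dahmen \cite{BD} proved finiteness with $l$ varying for classes of Klein forms, which have degree $3$, $4$, $6$ or $12$, and argued heuristically that their criterion holds for most cubic forms. The forms $x^r+y^r$ have also been much studied (see \cite{Fr1,Fr2}).

The third question has been answered for squares. Bhargava \cite{Bh} showed that most forms of large even degree represent no square, and Swaminathan \cite{Sw} treated odd degree with a fixed leading coefficient. We know of no earlier result that bounds the exponent for a positive proportion of the locally soluble forms of any degree. Our main result does so for most totally real forms.

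\begin{thm}\label{most}
Let $S$ be a finite set of primes and let $\epsilon>0$. For every sufficiently large $n$, the totally real forms $F$ of degree $n$ with the following properties have lower density at least $1-\epsilon$.
\begin{enumerate}[(a)]
\item There is a constant $l_0(F,S)$ such that (\ref{main}) has no solution with $l>l_0(F,S)$ prime and $d$ an $S$-unit.
\item For each $S$-unit $d\in\Z$, equation (\ref{main}) has finitely many solutions $(x,y,z,l)$.
\end{enumerate}
\end{thm}

This is not explained by congruences. More than four fifths of the forms have no fixed prime divisor. For these, $F(x,y)=z^l$ has a primitive solution in every $\Z_p$ whenever $\gcd(l,n)=1$, since a unit value can be rescaled to an $l$th power.

Billerey's conjecture for all forms remains open. Our proof uses Hilbert modular forms, and so needs the roots to be real. It does not give density $1$ in a fixed degree, and the constant $l_0$ is ineffective.

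\subsection{Obstructions}
For irreducible $F$, let $\theta$ be a root of $f$. Put $K=\Q(\theta)$, and let $I$ be the fractional ideal generated by $1$ and $\theta$. Write $\kappa(\theta_i)$ for the conjugates of $\kappa\in K$. If $S$ is a finite set of primes containing $2$, call $F$ \emph{$S$-generic} when
\begin{itemize}
\item $f$ has Galois group $S_n$;
\item $p^2\nmid\Delta$ for every prime $p\notin S$;
\item some prime $p_0\notin S$ divides $\Delta$ but not $f_0$.
\end{itemize}

For $l=2$, descent studies the class of $x-\theta y$ modulo squares \cite{BrSt}. For odd $l$ this class is ramified at the primes dividing $z$ and appears to give no information. Nevertheless an obstruction of the same kind applies to all large prime exponents.

\begin{thm}\label{descent}
Let $F$ be totally real and $S$-generic of degree $n\ge12$. Suppose that, for infinitely many primes $l$, equation (\ref{main}) has a solution with $d$ an $S$-unit. Then there is $\kappa\in K^*$ such that:
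\begin{enumerate}[(i)]
\item the sequence $\kappa(\theta_1),\ldots,\kappa(\theta_n)$ changes sign at most once;
\item $\ord_\fp(\kappa)\equiv\ord_\fp(I)\pmod 2$ for every prime $\fp$ of $K$ not above $S$;
\item for every prime $q\equiv1\pmod4$ with $q\notin S$ and $q\nmid f_0\Delta$, there are integers $x,y$ with $q\nmid F(x,y)$ such that $\kappa/(x-\theta y)$ is a square in $K_\fq$ for all $\fq\mid q$ of degree at least $3$.
\end{enumerate}
\end{thm}

The proof uses the Frey curves of all $\binom n3$ cubic factors of $F$ together. Several Frey curves were combined in a different way in \cite{BMS}, and quadratic residue symbols were read off from a Frey curve's number of points modulo $8$ in \cite{BeSi}. Theorem \ref{most} is deduced using the counts of pairs of quadratic forms in \cite{Bh,HSV}.

Small degrees can be reached by forcing a fixed prime to divide $z$. This device was applied to elliptic divisibility sequences by Reynolds \cite{Rey} and, over totally real fields, by Nowroozi and Siksek \cite{NS}.

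\begin{thm}\label{every}
Let $F$ be irreducible and totally real of degree $n\ge4$, with
\[
F\equiv xy(x+y)\bigl((x-y)^{n-3}+3y^{n-3}\bigr)\pmod 9 .
\]
Then (\ref{main}) with $d=1$ has finitely many solutions $(x,y,z,l)$ with $l\ge\max\{2,7-n\}$.
\end{thm}

These forms have positive density. They have a simple root modulo $3$, so the congruence causes no $3$-adic obstruction.

\section{Properties of binary forms}

Let $F$ be irreducible, let $L$ be the splitting field of $f$, and let $\fd$ be the different of $K$. Fix a prime $\fP$ of $L$. Put $\gamma_i=1$ if $\theta_i$ is integral at $\fP$, and $\gamma_i=\theta_i$ otherwise. For coprime integers $x,y$ put
\[
\eta_{ij}=\frac{\theta_i-\theta_j}{\gamma_i\gamma_j},\qquad \xi_i=\frac{x-\theta_iy}{\gamma_i}.
\]
These numbers are integral at $\fP$, and $\eta_{ij}$ lies in the ideal generated by $\xi_i$ and $\xi_j$. Moreover, $\eta_{ij}$ is a unit exactly when $\theta_i$ and $\theta_j$ have different reductions in $\mathbb P^1$.

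\begin{lem}\label{local}
Suppose that $\fP$ lies above an odd prime $p$ with $p^2\nmid\Delta$.
\begin{enumerate}[(a)]
\item If $p\nmid\Delta$ then $\fP$ is unramified and every $\eta_{ij}$ is a unit. If $p\mid\Delta$ then inertia at $\fP$ is generated by a transposition $(r\,s)$, the number $\eta_{rs}$ is a uniformizer, and $\eta_{ij}$ is a unit for every other pair.
\item The ideals $\fd$ and $f'(\theta)I^{2-n}$ agree above $p$.
\item If (\ref{main}) holds and $p\nmid d$ then every $\xi_i$ is a unit, with at most one exception. The exception is a unit times $z^l$, and is neither $\xi_r$ nor $\xi_s$.
\end{enumerate}
\end{lem}

\begin{proof}
The order attached to $F$ has discriminant $\Delta$ (see \cite[Section 2]{Bh}), so it is maximal at $p$. Hence inertia is trivial or generated by a transposition, according as $\ord_p(\Delta)$ is $0$ or $1$. The form is primitive at $p$, so $f_0\prod\gamma_i$ is a unit by Gauss's lemma. Thus, up to units,
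\[
\Delta=\prod_{i<j}\eta_{ij}^2,\qquad f'(\theta_i)\gamma_i^{2-n}=\prod_{j\ne i}\eta_{ij},\qquad F(x,y)=\prod_i\xi_i .
\]
Roots exchanged by inertia have the same reduction, so the first identity gives (a). The second then gives (b).

If $\xi_i$ and $\xi_j$ are both non-units then $\{i,j\}=\{r,s\}$. The conjugates $\xi_r,\xi_s$ have the same valuation, which is at most that of $\eta_{rs}$. Were it positive we would have $\ord_pF(x,y)=1$, contrary to (\ref{main}). This proves (c).
\end{proof}

For a place $v$ of $\Q$, let $K_v=K\otimes\Q_v$, and let $\omega_v$ be its number of field factors. For totally real forms $\omega_\infty=n$.

\begin{lem}\label{dens}
\begin{enumerate}[(a)]
\item For $n\ge5$ the $S$-generic forms have density
\[
\prod_{p\notin S}(1-p^{-2})(1-2p^{-2}+p^{-3}),
\]
the factor at $p$ being the measure of the set $p^2\nmid\Delta$. Imposing congruence conditions at finitely many primes replaces the factors at those primes by the corresponding measures.
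\item Fix a prime $p$. As $n\to\infty$, the measure of the set of $F\in\Z_p^{n+1}$ with $\omega_p>2\log n$ tends to $0$. So does the measure of the set with $p\nmid\Delta$ and $\omega_p<\frac12\log n$.
\end{enumerate}
\end{lem}

\begin{proof}
For the condition $p^2\nmid\Delta$, part (a) is the squarefree sieve of \cite[Theorems 1 and 5]{BSW}, with local conditions at finitely many places as in the remark after Theorem 6 there. By Hilbert's irreducibility theorem almost all forms have Galois group $S_n$. Almost all have a prime $p_0$, because the set where $\ord_p(\Delta)=1$ and $p\nmid f_0$ has measure $\gg1/p$.

For (b), $\omega_p$ is at most the number of irreducible factors, with multiplicity, of the primitive part of $F$ modulo $p$. Equality holds if $p\nmid\Delta$. That number has mean and variance asymptotic to $\log n$ \cite{FlSo}.
\end{proof}

Let $\Sigma$ be a finite set of primes containing $2$. A \emph{cell} is the set of totally real forms which have a given sign of $f_0$ and lie in a given ball $U_p\subset\Z_p^{n+1}$ for each $p\in\Sigma$. We require $f_0\Delta\ne0$ on $U_p$. We also take $U_p$ so small that, by Krasner's lemma, the algebras $K_p$ can be identified with one another, with $\theta$ continuous in $F$ and the square classes of $f_0$ and $f'(\theta)$ constant. The ordering of the roots identifies $K_\infty$ with $\mathbb R^n$.

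\begin{prop}\label{count}
Let $n\ge5$. Fix a cell and an element $\beta$ of $\prod_{v\in\Sigma\cup\{\infty\}}K_v^*/K_v^{*2}$. For each $\Sigma$-generic $F$ in the cell, count the classes $\alpha\in K^*/K^{*2}$ with image $\beta$ such that
\[
\ord_\fp(\alpha)\equiv(n-1)\ord_\fp(I)\pmod2\qquad\text{for all $\fp$ not above $\Sigma$}.
\]
If $n$ is odd, assume that each component of $\beta$ has square norm, and omit $\alpha=1$. Then the upper limit of the average of this count is at most
\[
\prod_{v\in\Sigma\cup\{\infty\}}2^{1-\omega_v}.
\]
\end{prop}

\begin{proof}
Let $G=\SL_n$ act on the space $V$ of pairs $(A,B)$ of symmetric matrices. The invariant form of a pair is $(-1)^{n(n-1)/2}\det(Ax-By)$. Every orbit is weighted by the reciprocal of the order of its stabilizer. Two known results are needed.

The first is Wood's parametrization \cite{Wo} (see \cite[Sections 2 and 3]{Bh}). Over $\Q_v$, the orbits with invariant form $F$ map onto the square classes $\alpha$ whose norm is $f_0^{n-3}$ times a square. The orbits above one class have total weight $2^{1-\omega_v}$. Over $\Z_p$, if the order attached to $F$ is maximal, the same holds for the classes such that $\alpha I^{n-3}$ is the square of an ideal. This last statement also holds over $\Z[1/\Sigma]$, where the weight of a class is $1$ for irreducible $F$.

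The second is the count of orbits in \cite[Section 4]{Bh} for even $n$ (see also \cite{BGW}) and in \cite{HSV} for odd $n$. Consider the $G(\Z)$-orbits of a given real type whose invariant form has Galois group $S_n$ and height less than $X$. Omit those with $\alpha=1$ if $n$ is odd, and allow locally constant $G(\Z_p)$-invariant weights at finitely many primes. Their number is asymptotic to the convergent product of the local masses, the Tamagawa number of $G$ being $1$. Here the mass at a place is the integral, over invariant forms, of the weighted number of $G(\Z_p)$-orbits or $G(\mathbb R)$-orbits.

For a class that we wish to count, $N(\alpha)/f_0^{n-3}$ is a square times a squarefree $\Sigma$-unit $c$. This $c$ is determined by $\beta$ and the cell, and is $1$ if $n$ is odd. So our classes correspond to $G(\Z[1/\Sigma])$-orbits with invariant form $cF$. By the product formula, scaling by a $\Sigma$-unit does not change the product of the masses.

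For $p\in\Sigma$, let $Y_p\subset V(\Q_p)$ consist of the pairs with invariant form in $cU_p$ and class $\beta_p$. Choose a compact open $G(\Z_p)$-stable subset of $Y_p$ which meets every $G(\Q_p)$-orbit in $Y_p$. Dividing its indicator function by the sum of its translates gives a locally constant function $\phi_p\ge0$ of compact support with
\[
\sum_{g\in G(\Z_p)\backslash G(\Q_p)}\phi_p(gw)=1\qquad(w\in Y_p).
\]
These sums are locally finite, because the action is proper where the discriminant is non-zero. Now
\[
G(\Z)\backslash G(\Z[1/\Sigma])=\prod_{p\in\Sigma}G(\Z_p)\backslash G(\Q_p).
\]
Our count is therefore the count of $G(\Z)$-orbits weighted by $\prod\phi_p$, to which the second result applies after clearing a fixed denominator. At each $v\in\Sigma\cup\{\infty\}$ the integrand in the mass is $2^{1-\omega_v}$.

Suppose that $p\notin\Sigma$ and $p^2\nmid\Delta$. There are $2^{\omega_p}$ square classes with the required valuations. Half of them have the required norm, since $K_p$ has an unramified factor. So the integrand is $1$. Impose $p^2\nmid\Delta$ for such $p$ up to some bound, and let the bound tend to infinity. Dividing by the number of forms, given by Lemma \ref{dens}(a), completes the proof.
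\end{proof}

\section{The modular approach over totally real fields}

All newforms are Hilbert newforms of parallel weight $2$. If $E$ is an elliptic curve over a number field, let $\mathcal N(E,l)$ be its conductor with those primes $\fq$ removed at which $E$ has multiplicative reduction and $l\mid\ord_\fq(\Delta_{\min})$.

\begin{prop}\label{lower}
Let $M$ be a totally real field. Let $E_l/M$ be elliptic curves indexed by an infinite set of primes $l$, with no $j$-invariant occurring infinitely often. Suppose that, at all $\fq$ outside a fixed finite set, $E_l$ is semistable and $l\mid\ord_\fq(\Delta_{\min})$. Then the following hold for an infinite subset of these $l$.
\begin{enumerate}[(a)]
\item The ideal $\mathcal N=\mathcal N(E_l,l)$ is constant, and $E_l[l]$ arises from a fixed newform of level $\mathcal N$ with rational eigenvalues.
\item If some prime divides $\mathcal N$ exactly once, there is a fixed elliptic curve $E'/M$ of conductor $\mathcal N$ with $E'[l]\cong E_l[l]$.
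\end{enumerate}
\end{prop}

\begin{proof}
We use Theorems 5--8 of \cite{FS}. Only finitely many $j$-invariants in $M$ are non-modular \cite{FLS}, so $E_l$ is modular for large $l$. It is semistable above $l$, so $E_l[l]$ is irreducible for large $l$, by Theorem 6 applied over the Galois closure of $M$. Level lowering, due to Fujiwara, Jarvis and Rajaei (Theorem 7), shows that $E_l[l]$ arises from a newform of level $\mathcal N(E_l,l)$. Conductor exponents are bounded, so one newform occurs for infinitely many $l$.

Rationality follows by an argument of Mazur. For almost all $\fq$, the eigenvalue $c_\fq$ is congruent to an integer of absolute value at most $N\fq+1$ modulo primes above infinitely many $l$. It therefore equals such an integer. This gives (a), and (b) is Theorem 8, due to Blasius and Hida.
\end{proof}

\begin{lem}\label{points}
Let $E,E'$ be elliptic curves over a number field with $E[l]\cong E'[l]$. Suppose that $E$ is semistable at $\fq$, that $E'$ has good reduction at $\fq$, and that $l>(1+\sqrt{N\fq})^2$. Then $E$ has good reduction at $\fq$, and the two reductions have the same number of points.
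\end{lem}

\begin{proof}
Multiplicative reduction would give $a_\fq(E')\equiv\pm(N\fq+1)\pmod l$, against Hasse's bound. So $a_\fq(E)\equiv a_\fq(E')\pmod l$, and the two sides differ by at most $4\sqrt{N\fq}<l$.
\end{proof}

\subsection{Frey curves for triples of roots}\label{frey}
For a set $T=\{i,j,k\}$ of three indices, put $L_T=\Q(\theta_i,\theta_j,\theta_k)$. Let $M_T$ be the subfield generated by the symmetric functions of these roots. To a solution of (\ref{main}) attach the curve
\[
E_T:\ Y^2=(X-e_i)(X-e_j)(X-e_k),\qquad e_i=\theta_ix+\theta_j\theta_ky .
\]
It is defined over $M_T$ and is, up to twist, Billerey's curve \cite{Bil} for the corresponding cubic factor of $F$. Its $j$-invariant is a non-constant function of $x/y$, and
\begin{equation}\label{diff}
e_j-e_k=(\theta_j-\theta_k)(x-\theta_iy)=\gamma_i\gamma_j\gamma_k\,\eta_{jk}\,\xi_i .
\end{equation}

Let $\fP$ lie above an odd prime $p$ with $p\nmid d$ and $p^2\nmid\Delta$. Lemma \ref{local} and (\ref{diff}) give the following at the prime below $\fP$.
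\begin{enumerate}
\item[(R1)] Suppose that the three roots have distinct reductions. Then the quadratic twist of $E_T$ by $\gamma_i\gamma_j\gamma_k$ is semistable over $L_T$, with $l\mid\ord(\Delta_{\min})$. If $p\nmid f_0$ then the same is true of $E_T$ over $M_T$.
\item[(R2)] Suppose that $p\mid\Delta$, $p\nmid f_0$ and $\{r,s\}\subset T$. Then $E_T$ has multiplicative reduction over $M_T$, with $\ord(\Delta_{\min})\equiv1\pmod l$.
\end{enumerate}

\subsection{Counting points modulo 8}
Write $\maj(a,b,c)=ab+bc+ca$ for the majority function on $\F_2^3$. Adding $1$ to all three arguments adds $1$ to its value. For a non-zero element $a$ of a finite or local field, let $\lambda(a)\in\F_2$ be $0$ if $a$ is a square and $1$ otherwise.

\begin{lem}\label{eight}
Let $e_1,e_2,e_3$ be distinct elements of a finite field whose order is $1$ modulo $4$. The number of points on the elliptic curve $Y^2=\prod(X-e_i)$ is congruent modulo $8$ to
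\[
4\maj\bigl(\lambda(e_2-e_3),\lambda(e_3-e_1),\lambda(e_1-e_2)\bigr).
\]
\end{lem}

\begin{proof}
The number is divisible by $4$, and is divisible by $8$ exactly when some $(e_i,0)$ is twice a rational point. By $2$-descent, this means that $e_i-e_j$ and $e_i-e_k$ are both squares. The result follows because $-1$ is a square.
\end{proof}

Suppose that $\delta_{ij}=\delta_{ji}\in\F_2$ is given for each pair of distinct indices. For $T=\{i,j,k\}$ and $u_i,u_j,u_k\in\F_2$ put
\[
m_T(\delta,u)=\maj(\delta_{jk}+u_i,\ \delta_{ki}+u_j,\ \delta_{ij}+u_k).
\]

\begin{lem}\label{rigid}
Let $n\ge12$, and let $b_T=(b_{i,T})_{i\in T}\in\F_2^T$ be given for each triple $T$. Suppose that for every $\delta$ there is $u\in\F_2^n$ such that
\begin{equation}\label{match}
m_T(\delta,b_T)=m_T(\delta,u)\qquad\text{for all }T.
\end{equation}
Then $b_{i,T}$ does not depend on $T$.
\end{lem}

\begin{proof}
Expanding gives
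\begin{equation}\label{expand}
m_T(\delta,u)+m_T(\delta,0)=\sum_{\{i,j\}\subset T}\bigl(u_iu_j+\delta_{ij}(u_i+u_j)\bigr).
\end{equation}
The sum of (\ref{expand}) over the four triples in a set of four indices is zero, because each pair occurs twice. By (\ref{match}), the corresponding sum for the $b_T$ vanishes for every $\delta$. The coefficient of $\delta_{ij}$ shows that $b_{i,T}+b_{j,T}$ is the same for all $T\supset\{i,j\}$. These common values sum to zero around each triangle. Hence there are $b\in\F_2^n$ and $c_T\in\F_2$ with $b_{i,T}=b_i+c_T$, and (\ref{match}) becomes
\begin{equation}\label{match2}
m_T(\delta,b)+c_T=m_T(\delta,u).
\end{equation}

Fix $u$ such that $u+b$ has support $J$ of size $a$, where $0<a<n$. If $i$ lies on one side of the partition defined by $J$ and $j,k$ lie on the other, then (\ref{expand}) and (\ref{match2}) prescribe $\delta_{ij}+\delta_{ik}$. So the $a(n-a)$ entries of $\delta$ which cross the partition are determined by any one of them. The proportion of $\delta$ satisfying (\ref{match2}) for some such $u$ is therefore at most
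\[
\sum_{a=1}^{n-1}\binom na2^{1-a(n-a)}\le4\sum_{a\ge1}\bigl(n2^{-n/2}\bigr)^a\le\frac{12}{13}.
\]
For any remaining $\delta$, the vector $u+b$ is constant, and (\ref{match2}) shows that every $c_T$ equals that constant.
\end{proof}

\section{Proof of Theorem \ref{most}}

\begin{proof}[Proof of Theorem \ref{most}]
We show that few forms have an element $\kappa$ as in Theorem \ref{descent}, which is proved in the next section. This gives (a). Part (b) follows. Indeed, by (a) any solution has $|z|>1$, and its exponent has a prime factor at most $l_0$. Each such prime allows finitely many pairs $(x,y)$ by \cite{DG}.

Enlarging $S$ strengthens the theorem. By Lemma \ref{dens}(a) we may assume that $2\in S$ and that the $S$-generic forms have density at least $1-\epsilon/4$ for all $n\ge5$. Choose a set $Q$ of $6|S|+6$ primes $q\equiv1\pmod4$ outside $S$ with $\sum_{q\in Q}3/q<\epsilon/4$, and put $\Sigma=S\cup Q$. The set where $q\mid f_0\Delta$ has measure at most $3/q$.

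By Lemma \ref{dens}(b), for large $n$ there are finitely many disjoint cells, of total density at least $1-\epsilon/2$, on which
\[
\omega_p\le2\log n\quad(p\in S),\qquad q\nmid f_0\Delta,\quad\omega_q\ge\tfrac12\log n\quad(q\in Q).
\]
We take them so small that $\theta$ is constant modulo each $q\in Q$. On these cells, $S$-generic and $\Sigma$-generic mean the same. It suffices to prove that, among the generic forms of each cell, those having a $\kappa$ have upper density $O(1/n)$. Here and below, implied constants depend only on $S$ and $Q$. Put
\[
R=\prod_{q\in Q}2^{\omega_q-1}\prod_{p\in S}2^{1-\omega_p}\gg n^{|Q|/3-2|S|}=n^2 .
\]

Let $t$ denote the image of $\kappa$ in $\prod_{v\in Q\cup\{\infty\}}K_v^*/K_v^{*2}$. Condition (i) allows $2n$ classes at infinity. At $q\in Q$ there are at most $q^2$ pairs $(x,y)$ modulo $q$, and at most $q^2$ primes of degree $1$ or $2$. So (ii) and (iii) allow at most $q^22^{q^2}$ classes at $q$. Thus $t$ lies in a set of size $O(n)$ which depends only on the cell.

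\emph{Suppose that $n$ is even.} The group $K_p^*/K_p^{*2}$ has order $4^{\omega_p}$ for odd $p$, and order $2^n4^{\omega_2}$ for $p=2$. By (ii), Proposition \ref{count} counts the class of $\kappa$. Summing over $t$ and over all classes at the primes of $S$ bounds the average number of $\kappa$ by
\[
O(n)\cdot2^n\prod_{p\in S}4^{\omega_p}\cdot2^{1-n}\prod_{p\in\Sigma}2^{1-\omega_p}\ll\frac nR\ll\frac1n .
\]

\emph{Suppose that $n$ is odd.} Now Proposition \ref{count} counts quadratic characters, and we use these to detect $\kappa$. The argument adapts the proof by root numbers of Hecke's theorem on the different (see \cite{Ar}).

Let $\mathcal A$ be the group of classes $\alpha\in K^*/K^{*2}$ which have square norm, are squares at all places above $S$, and have even valuation at all primes not above $\Sigma$. By Dirichlet's theorem, the $\Sigma$-units of square norm span a space of dimension $n-1+\sum_{p\in\Sigma}(\omega_p-1)$ modulo squares. The classes of square norm in $\prod_{p\in S}K_p^*/K_p^{*2}$ form a space of dimension $n-1+\sum_{p\in S}2(\omega_p-1)$. Hence $|\mathcal A|\ge R$.

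Let $\mathcal B$ be the group of classes of square norm in $\prod_{v\in Q\cup\{\infty\}}K_v^*/K_v^{*2}$. Its order is $2^{n-1}\prod_{q\in Q}4^{\omega_q-1}$. By Proposition \ref{count}, each $\beta\in\mathcal B$ is on average the image of at most $R/|\mathcal B|$ non-trivial elements of $\mathcal A$.

Fix one of the possible $t$. For $\beta\in\mathcal B$ define
\[
\psi(\beta)=\prod_{w}W_w(\beta)\,\bigl(\beta,f'(\theta)t\bigr)_w .
\]
Here $w$ runs over the places of $K$ above $Q\cup\{\infty\}$, the symbol $(\ ,\ )_w$ is the Hilbert symbol, and $W_w(\beta)$ is the local root number of the character $(\beta,\cdot)_w$ \cite{Ta}. The function $\psi$ depends only on $t$ and the cell.

For $\alpha\in\mathcal A$, let $\chi_\alpha$ be the associated quadratic character. Its global root number is $1$, as is clear when $\alpha=1$ and follows otherwise from $L(s,\chi_\alpha)=\zeta_{K(\sqrt\alpha)}(s)/\zeta_K(s)$. Its local root number is $1$ above $S$. At a prime not above $\Sigma$, it is the value of $\chi_\alpha$ on the local different. So, if $\fd'$ is the part of $\fd$ prime to $\Sigma$, then
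\[
\psi(\alpha)=\chi_\alpha(\fd')\prod_w\bigl(\alpha,f'(\theta)t\bigr)_w .
\]
Thus $\psi$ induces a character of $\mathcal A$ for every generic $F$ in the cell.

If $F$ has a $\kappa$ with image $t$, this character is trivial. Indeed, by (ii) and Lemma \ref{local}(b), the ideal of $f'(\theta)\kappa$ is $\fd'$ times a square away from $\Sigma$. Hilbert reciprocity for $\alpha$ and $f'(\theta)\kappa$ then gives $\psi(\alpha)=1$. Consequently
\begin{equation}\label{bias}
\sum_{\alpha\in\mathcal A}\bigl(1+\operatorname{Re}\psi(\alpha)\bigr)\ge
\begin{cases}2R&\text{if $F$ has a $\kappa$ with image $t$,}\\ R&\text{in all cases.}\end{cases}
\end{equation}

The mean of $\psi$ on $\mathcal B$ is a product over $Q\cup\{\infty\}$ of numbers of absolute value at most $1$. The sign character has root number $\pm\sqrt{-1}$. So, for certain $\zeta_i=\pm\sqrt{-1}$, the factor at infinity is
\[
2^{1-n}\sum_{|J|\text{ even}}\ \prod_{i\in J}\zeta_i=2^{-n}\Bigl(\prod_{i=1}^n(1+\zeta_i)+\prod_{i=1}^n(1-\zeta_i)\Bigr),
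\]
where $J$ runs over subsets of $\{1,\ldots,n\}$. This has absolute value at most $2^{1-n/2}$.

The terms in (\ref{bias}) are non-negative, and $\alpha=1$ contributes $2$. Hence the upper average of the left side is at most $2+R(1+2^{1-n/2})$. The forms having a $\kappa$ with image $t$ therefore have upper density at most $2/R+2^{1-n/2}$. Summing over the $O(n)$ choices of $t$ gives $O(1/n)$, as required.
\end{proof}

\section{Proof of Theorem \ref{descent}}

\begin{proof}[Proof of Theorem \ref{descent}]
We first replace each Frey curve by a curve independent of $l$. We then show that the square classes attached to these curves fit together and come from $K$. Finally we check the local conditions. Choose a solution $(x_l,y_l,z_l)$ for each of infinitely many primes $l$, and write $E_{T,l}$ for its Frey curves. Identify $\gal(L/\Q)$ with $S_n$.

\emph{Step 1: fixed curves.} Let $T=\{1,2,3\}$. We claim that there is $E'_T/M_T$ such that, for infinitely many $l$,
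\begin{equation}\label{cong}
E'_T[l]\cong E_{T,l}[l]\quad\text{and}\quad E'_T\text{ has conductor }\mathcal N(E_{T,l},l).
\end{equation}
If one pair $(x_l,y_l)$ occurs infinitely often, its Frey curve will do. Otherwise Proposition \ref{lower} applies, by (R1). Some prime of $L$ above $p_0$ has inertia $(1\,2)$, and (R2) then supplies a prime dividing $\mathcal N$ exactly once. This proves the claim, and we keep only these $l$.

By Lemma \ref{points}, the traces of Frobenius on $E'_T[2]$ agree at almost all primes with those on $E_{T,l}[2]$. The latter module is irreducible and independent of $l$. By the Chebotarev and Brauer--Nesbitt theorems the two modules are isomorphic. So we can write
\[
E'_T:\ Y^2=\prod_{i\in T}(X-e'_{i,T}),
\]
where the absolute Galois group of $M_T$ permutes the $e'_{i,T}$ as it permutes $T$. Setting $e'_{\sigma i,\sigma T}=\sigma e'_{i,T}$ for $\sigma\in S_n$ defines $E'_T$ for all triples, and (\ref{cong}) holds for each. Guided by (\ref{diff}), put
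\[
\kappa_{i,T}=\frac{e'_{j,T}-e'_{k,T}}{\theta_j-\theta_k}\in L_T^*\qquad(T=\{i,j,k\}).
\]
Then $\sigma\kappa_{i,T}=\kappa_{\sigma i,\sigma T}$. Changing the model of $E'_T$ multiplies these numbers by a square.

\emph{Step 2: independence.} Let $\fP\mid p_0$ have inertia $(r\,s)$. We claim that every $\kappa_{i,T}$ has even valuation at $\fP$. If $\{r,s\}\not\subset T$, then $E'_T$ has good reduction by (R1) and (\ref{cong}), and the claim follows.

If $T=\{r,s,k\}$, then $E'_T$ has multiplicative reduction by (R2) and (\ref{cong}). Take a minimal model over the completion of $M_T$. Inertia negates $e'_{r,T}-e'_{s,T}$, so this difference has odd positive valuation. The other two differences are units, because the reduction has a node. The differences of $\theta_r,\theta_s,\theta_k$ have valuations of the same parities, by Lemma \ref{local}(a). This proves the claim.

Put $L'=L(\sqrt{-1})$. Every pair $\{r,s\}$ occurs for some $\fP\mid p_0$. So there is a prime of $L'$ at which $\theta_r-\theta_s$ has odd valuation, while all other differences of roots and all the $\kappa_{i,T}$ have even valuation. Hence the $\binom n2$ differences are independent in $L'^*/L'^{*2}$ modulo the subgroup generated by the $\kappa_{i,T}$.

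\emph{Step 3: comparison of triples.} Take any homomorphism from that subgroup to $\F_2$, and let $b_{i,T}$ be its value on $\kappa_{i,T}$. Let $\delta$ be arbitrary. By Step 2, Kummer theory and Chebotarev's theorem, there are infinitely many primes of $L'$ at which
\[
\lambda(\kappa_{i,T})=b_{i,T}\quad\text{and}\quad\lambda(\theta_i-\theta_j)=\delta_{ij}\qquad\text{for all }i,j,T.
\]
Fix one, not above $S$ and not dividing $f_0\Delta$, at which all the $\kappa_{i,T}$ are units. Then choose $l$ so large that Lemma \ref{points} applies at this prime, and put $u_i=\lambda(x_l-\theta_iy_l)$. Lemma \ref{eight} and (\ref{diff}) give (\ref{match}). By Lemma \ref{rigid}, $b_{i,T}$ does not depend on $T$.

Since the homomorphism was arbitrary, each ratio $\kappa_{i,T}/\kappa_{i,T'}$ is a square in $L'$, and so lies in $\pm L^{*2}$. The sign is well defined, because $L$ is real. By conjugation, the sign attached to $\kappa_{1,\{1,2,j\}}/\kappa_{1,\{1,2,k\}}$ is the same for all distinct $j,k\ge3$. The ratios for $(j,k)=(3,4),(4,5),(5,3)$ have product $1$, so this sign is $+$. Changing one index at a time shows that the class of $\kappa_{i,T}$ in $L^*/L^{*2}$ does not depend on $T$.

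\emph{Step 4: descent to $K$.} Take $\theta=\theta_1$ and $T=\{1,2,3\}$. The class of $\kappa_{1,T}$ is fixed by $\gal(L/K)=S_{n-1}$. There is an exact inflation--restriction sequence
\[
K^*/K^{*2}\longrightarrow(L^*/L^{*2})^{S_{n-1}}\longrightarrow H^2(S_{n-1},\F_2).
\]
As $\kappa_{1,T}\in L_T$, its image on the right restricts to zero on $\gal(L/L_T)=S_{n-3}$. Restriction from $H^2(S_m,\F_2)$ to $H^2(S_{m-1},\F_2)$ is an isomorphism for $m\ge5$ \cite{Na}. So there is $\kappa\in K^*$ such that $\kappa_{1,T}/\kappa$ is a square in $L$.

The only quadratic extension of $L_T$ in $L$ is $L_T(\sqrt\Delta)$. After multiplying $\kappa$ by $\Delta$ if necessary, and conjugating, we obtain
\begin{equation}\label{glue}
\kappa_{i,T}\in\kappa(\theta_i)L_T^{*2}\qquad\text{for all $T$ and all }i\in T.
\end{equation}

\emph{Step 5: the local conditions.} For $T=\{i,j,k\}$ with $i<j<k$ we have
\[
(\theta_k-\theta_i)\kappa_{j,T}=(\theta_k-\theta_j)\kappa_{i,T}+(\theta_j-\theta_i)\kappa_{k,T}.
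\]
By (\ref{glue}), if $\kappa(\theta_i)$ and $\kappa(\theta_k)$ have the same sign then $\kappa(\theta_j)$ has it too. This is (i).

For (ii), take $\fP$ above $\fp$. By Lemma \ref{local}(a) we can choose $T=\{1,j,k\}$ such that $\theta_j$ and $\theta_k$ reduce to finite simple roots. Then $\gamma_j=\gamma_k=1$, and the prime of $L_T$ below $\fP$ is unramified over $\fp$. By (R1) and (\ref{cong}), the twist of $E'_T$ by $\gamma_1$ has unramified $l$-torsion at this prime for infinitely many $l$. By the N\'eron--Ogg--Shafarevich criterion it has good reduction. So $\kappa_{1,T}/\gamma_1$ has even valuation in $L_T$. Since $\ord_\fp(\gamma_1)=\ord_\fp(I)$, condition (ii) follows from (\ref{glue}).

For (iii), fix $l$ so large that Lemma \ref{points} applies at all primes above $q$ of all the fields $L_T$. Take $(x,y)=(x_l,y_l)$. All the Frey curves have good reduction above $q$, so $q\nmid F(x,y)$.

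Let $\fq\mid q$ have degree at least $3$. Embed $L$ in $\overline\Q_q$, and let $T$ index three roots of the factor of $f$ over $\Q_q$ which belongs to $\fq$. The extension $K_\fq/\Q_q$ is unramified, hence Galois, so $K_\fq$ is the completion of $L_T$. For $i\in T$, the numbers $\kappa(\theta_i)$ are conjugate over $\Q_q$ and have even valuation. So $\lambda$ takes a single value $b$ on them. In the same way it takes a single value $u$ on the $x-\theta_iy$. With $\delta_{ij}=\lambda(\theta_i-\theta_j)$, Lemmas \ref{points} and \ref{eight} and (\ref{glue}) give
\[
m_T(\delta,0)+b=m_T(\delta,0)+u .
\]
Thus $b=u$, which is (iii).
\end{proof}

\section{Proof of Theorem \ref{every}}

\begin{proof}[Proof of Theorem \ref{every}]
Suppose that there are solutions for infinitely many primes $l$. Every point of $\mathbb P^1(\F_3)$ is a root of $F$, so $3\mid z$. If $n=4$, all four roots are simple. If $n\ge5$, the roots $0,-1,\infty$ are simple, and $x\equiv y\pmod3$ is impossible because it gives $\ord_3F(x,y)=1$. In either case $(x:y)$ reduces to one of at least three simple roots.

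Fix a prime $\fP\mid3$ of $L$. For infinitely many of the solutions we can use the same triple $T=\{i,j,k\}$ of roots with simple reductions, where $\theta_i$ has the same reduction as $(x:y)$. Then the three $\eta$ belonging to $T$ are units, as are $\xi_j$ and $\xi_k$, while $\xi_i$ is a unit times $z^l$.

Let $E_l/L$ be the twist of $E_T$ by $\gamma_i\gamma_j\gamma_k$. By (\ref{diff}), it has multiplicative reduction at $\fP$, and $\ord_\fP(\Delta_{\min})$ is a positive multiple of $l$. In particular no $j$-invariant occurs infinitely often. By (R1), Proposition \ref{lower}(a) applies. It gives a newform of level prime to $\fP$ whose eigenvalue satisfies
\[
c_\fP\equiv\pm(N\fP+1)\pmod l
\]
for infinitely many $l$. This contradicts the bound $|c_\fP|\le2\sqrt{N\fP}$ \cite{Bl}.

So only finitely many prime exponents occur, and in particular there is no solution with $|z|=1$. Every $l\ge3$ is divisible by $4$ or by an odd prime, so the theorem follows from \cite{DG}.
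\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} J.~V. Armitage, \emph{On a theorem of Hecke in number fields and function fields}, Invent. Math. \textbf{2} (1967), 238--246.

\bibitem{BD} M.~A. Bennett and S.~R. Dahmen, \emph{Klein forms and the generalized superelliptic equation}, Ann. of Math. (2) \textbf{177} (2013), 171--239.

\bibitem{BeSi} M.~A. Bennett and S.~Siksek, \emph{A conjecture of Erd\H{o}s, supersingular primes and short character sums}, Ann. of Math. (2) \textbf{191} (2020), 355--392.

\bibitem{Bh} M.~Bhargava, \emph{Most hyperelliptic curves over $\Q$ have no rational points}, arXiv:1308.0395.

\bibitem{BGW} M.~Bhargava, B.~H. Gross and X.~Wang, \emph{A positive proportion of locally soluble hyperelliptic curves over $\Q$ have no point over any odd degree extension}, J. Amer. Math. Soc. \textbf{30} (2017), 451--493.

\bibitem{BSW} M.~Bhargava, A.~Shankar and X.~Wang, \emph{Squarefree values of polynomial discriminants II}, arXiv:2207.05592.

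\bibitem{Bil} N.~Billerey, \emph{Formes homog\`enes de degr\'e $3$ et puissances $p$-i\`emes}, J. Number Theory \textbf{128} (2008), 1272--1294.

\bibitem{Bl} D.~Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, Noncommutative geometry and number theory, Vieweg, 2006, pp.~35--56.

\bibitem{BrSt} N.~Bruin and M.~Stoll, \emph{Two-cover descent on hyperelliptic curves}, Math. Comp. \textbf{78} (2009), 2347--2370.

\bibitem{BMS} Y.~Bugeaud, M.~Mignotte and S.~Siksek, \emph{A multi-Frey approach to some multi-parameter families of Diophantine equations}, Canad. J. Math. \textbf{60} (2008), 491--519.

\bibitem{DG} H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem{FlSo} P.~Flajolet and M.~Soria, \emph{Gaussian limiting distributions for the number of components in combinatorial structures}, J. Combin. Theory Ser. A \textbf{53} (1990), 165--182.

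\bibitem{Fr1} N.~Freitas, \emph{Recipes to Fermat-type equations of the form $x^r+y^r=Cz^p$}, Math. Z. \textbf{279} (2015), 605--639.

\bibitem{Fr2} N.~Freitas, \emph{On Fermat-type equations of signature $(r,r,p)$}, arXiv:2609.32509.

\bibitem{FLS} N.~Freitas, B.~V. Le Hung and S.~Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. \textbf{201} (2015), 159--206.

\bibitem{FS} N.~Freitas and S.~Siksek, \emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}, Compos. Math. \textbf{151} (2015), 1395--1415.

\bibitem{HSV} W.~Ho, A.~Shankar and I.~Varma, \emph{Odd degree number fields with odd class number}, Duke Math. J. \textbf{167} (2018), 995--1047.

\bibitem{Na} M.~Nakaoka, \emph{Decomposition theorem for homology groups of symmetric groups}, Ann. of Math. (2) \textbf{71} (1960), 16--42.

\bibitem{NS} M.~Nowroozi and S.~Siksek, \emph{Perfect powers in elliptic divisibility sequences}, Bull. London Math. Soc. \textbf{56} (2024).

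\bibitem{Rey} J.~Reynolds, \emph{Perfect powers generated by the twisted Fermat cubic}, arXiv preprint, 2011.

\bibitem{ST} A.~Schinzel and R.~Tijdeman, \emph{On the equation $y^m=P(x)$}, Acta Arith. \textbf{31} (1976), 199--204.

\bibitem{Sw} A.~Swaminathan, \emph{Most odd-degree binary forms fail to primitively represent a square}, arXiv:1910.12409.

\bibitem{Ta} J.~Tate, \emph{Local constants}, Algebraic number fields (Durham, 1975), Academic Press, 1977, pp.~89--131.

\bibitem{Wo} M.~M. Wood, \emph{Parametrization of ideal classes in rings associated to binary forms}, J. Reine Angew. Math. \textbf{689} (2014), 169--199.

\end{thebibliography}

\end{document}
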